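\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\base}{base}
\DeclareMathOperator{\peak}{peak}
\DeclareMathOperator{\price}{price}
\DeclareMathOperator{\cut}{cut}

\title{Waiting in Batches: Optimal Online Matching with\\ Noncrossing Delays on Every Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
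In online matching with delays, requests arrive in a metric space and must be paired, at a cost equal to the distances within the pairs plus the delay penalties of the requests. Azar, Gan, Lewkowicz, Sun and Umboh recently introduced noncrossing delay functions, which may differ between requests and are revealed only as time passes. They gave a randomized $O(\log n\log\Delta+\log^2\Delta)$-competitive algorithm for $n$-point metrics of aspect ratio $\Delta$.

We give a deterministic nonclairvoyant $O(\log n/\log\log n)$-competitive algorithm for noncrossing delays that needs no advance knowledge of the metric. This matches the randomized lower bound of Ashlagi et al. It is new even for identical linear delays, where the best ratios were $O(\log n)$ with randomization and $O(\log m)$ without it, for $m$ requests. The algorithm is in fact optimal up to a constant factor on every individual metric space: the best ratio is $\Theta(\log N/\log\log N)$, where $N$ is the number of points on the longest rough copy of a line in the space. In particular, it is constant on all ultrametrics. We also weaken the noncrossing condition to approximate subadditivity, and determine the optimal ratio in that setting.
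\end{abstract}

\section{Introduction}\label{sec:intro}

An online algorithm that may postpone its decisions can learn more before it commits, but it pays for the wait. Matching with delays, introduced by Emek, Kutten and Wattenhofer~\cite{EKW16}, is a basic example of this trade-off. A gaming platform, for instance, wants to pair players of similar strength without keeping any of them waiting for long.

Two gaps remain in our understanding of the problem. The first is in the original model of linear delays. On $n$-point metrics the best upper bound, $O(\log n)$~\cite{ACK17}, and the best lower bound, $\Omega(\log n/\log\log n)$~\cite{Ash17}, both date from 2017. The second gap opens when requests have different delay functions, where the only polylogarithmic guarantee also depends on the aspect ratio of the metric~\cite{AGLSU26}. This paper closes both gaps with one deterministic algorithm.

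\paragraph{Problem Definition:}
A request $r$ appears at time $a(r)$ at a point $\ell(r)$ of a metric space $(X,d)$. It has a nondecreasing delay function $f_r$ with $f_r(a(r))=0$. Matching two pending requests $u,v$ at time $t$ costs
\[
 d(\ell(u),\ell(v))+f_u(t)+f_v(t).
\]
All requests have to be matched, and the goal is to minimize the total cost. An algorithm is \emph{nonclairvoyant} if it sees the delay functions only up to the current time.

\paragraph{Previous delay setting:}
Most earlier work gives all requests the same known linear or concave function of the waiting time. Azar, Gan, Lewkowicz, Sun and Umboh~\cite{AGLSU26} generalized this to \emph{noncrossing} delays: of any two requests, the earlier one always has at least as much delay, and the later one always gains delay at least as fast. They gave nonclairvoyant algorithms with ratio $O(1)$ on a single point and, using randomization, $O(\log n\log\Delta+\log^2\Delta)$ on metrics of aspect ratio $\Delta$. They asked whether $O(\log n)$ is achievable, and whether the noncrossing condition can be relaxed.

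\paragraph{Our delay setting:}
We work with noncrossing delays and with the following larger classes. For $\kappa\ge1$, an instance is \emph{$\kappa$-subadditive} if
\[
 f_r(t)\le\kappa\sum_{i=1}^k f_{r_i}(t_i)
 \qquad\text{whenever}\qquad
 [a(r),t]\subseteq\bigcup_{i=1}^k[a(r_i),t_i].
\]
In words, one wait costs at most $\kappa$ times as much as any collection of waits that covers it. Noncrossing instances are $1$-subadditive. An instance is $\kappa$-subadditive if all delay rates vary arbitrarily within $[1,\kappa]$. The same is true if $f_r(t)=w_r\,\phi(t-a(r))$ with weights $w_r\in[1,\kappa]$ and a nondecreasing subadditive $\phi$.

\paragraph{Our Contributions:}
Logarithms are in base $2$, and $\log n/\log\log n$ is read as a constant for bounded $n$.

\begin{theorem}\label{thm:main}
There is a deterministic nonclairvoyant $O(\log n/\log\log n)$-competitive algorithm for online matching with noncrossing delays, where $n$ is the number of distinct locations of the requests. It needs no advance knowledge of the metric space or of $n$.
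\end{theorem}

By~\cite{Ash17}, this ratio cannot be improved, even by randomized algorithms for identical linear delays. Since $n$ is at most the number $m$ of requests, it also improves the recent deterministic $O(\log m)$ bounds~\cite{ACKPZ26,Kuo26}. See Table~\ref{tab:results}.

\begin{table}[ht]
\centering
\small
\begin{tabular}{lllll}
\toprule
Delays & Ratio & Algorithm & Metric & Reference\\
\midrule
identical linear & $O(\log n)$ & randomized & known & \cite{ACK17}\\
identical concave & $O(\log n)$ & randomized & known & \cite{ARV21}\\
identical linear & $O(\log m)$ & deterministic & unknown & \cite{ACKPZ26,Kuo26}\\
identical concave & $O(\log m)$ & deterministic & unknown & \cite{ACKPZ26}\\
noncrossing & $O(\log n\log\Delta+\log^2\Delta)$ & randomized & known & \cite{AGLSU26}\\
noncrossing & $O(\log n/\log\log n)$ & deterministic & unknown & Theorem~\ref{thm:main}\\
\midrule
identical linear & $\Omega(\log n/\log\log n)$ & randomized & known & \cite{Ash17}\\
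\bottomrule
\end{tabular}
\caption{Competitive ratios on general metrics.}\label{tab:results}
\end{table}

The lower bound of~\cite{Ash17} uses equally spaced points on a line. We show that lines are the only source of difficulty. Call points $x_1,\dots,x_k$ a \emph{rough line} if, for some $\delta>0$,
\[
 d(x_i,x_j)\ge\delta|i-j|\ \text{ for all } i,j,
 \qquad\text{and}\qquad
 \sum_{i=1}^{k-1}d(x_i,x_{i+1})\le2\delta(k-1).
\]
The \emph{line size} $N(X)$ is the supremum of $k$ over the rough lines in $X$.

\begin{theorem}\label{thm:every}
On every metric space of finite line size $N$, the algorithm of Theorem~\ref{thm:main} is $O(\log N/\log\log N)$-competitive. On the same space, every randomized algorithm has ratio $\Omega(\log N/\log\log N)$, even for identical linear delays. The hidden constants are absolute. If $N$ is infinite, then no algorithm has a bounded ratio.
\end{theorem}

We have $N\le\min\{n,2\Delta+1\}$, and $N=O(1)$ on ultrametrics (Observation~\ref{obs:size}). So the ratio is also $O(\log\Delta/\log\log\Delta)$, and it is constant on the leaves of a hierarchically separated tree (HST) of any height. Our last theorem goes beyond noncrossing delays. Let
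\[
 \Lambda(N,\kappa)=\kappa+\frac{\log N}{\log\bigl(2+\frac{\log N}{\kappa}\bigr)}.
\]

\begin{theorem}\label{thm:kappa}
For every $\kappa\ge1$ and every metric space of finite line size $N$, the optimal nonclairvoyant competitive ratio for $\kappa$-subadditive delays is $\Theta(\Lambda(N,\kappa))$. The upper bound is attained by a deterministic algorithm that knows $\kappa$ but not the metric. The lower bound holds for randomized algorithms.
\end{theorem}

For example, the ratio remains $O(\log n/\log\log n)$ when $\kappa\le(\log n)^{0.99}$.

\subsection{Our Techniques}

A natural plan is to build a forest on the requests, of cost $O(\OPT)$, and to match along its paths. The trouble is that one edge may be reused at each of logarithmically many scales of delay. Suppose that we make every request wait until its delay has grown by a further factor of about $\mu$, and then match many requests at once. Only one scale in every $\log\mu$ survives, so we can hope for a ratio of $O(\mu+\log_\mu n)$. This works only if the total delay \emph{before} the extra wait is $O(\OPT)$. Our algorithm achieves this in three stages.

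\paragraph{Buying a forest.}
The first stage grows clusters in the manner of Goemans and Williamson~\cite{GW95}. As in the online version of Bienkowski, Kraska, Liu and Schmidt~\cite{BKLS18}, every odd cluster has one free request. We take from Ahmadian, Chawla, Kumar, Purohit and Zhang~\cite{ACKPZ26} the idea of slowing the growth by a constant factor, which they showed makes the primal--dual gap constant for linear delays. With noncrossing delays, different clusters grow at different speeds. We handle this by decomposing the delays into \emph{slices}. In each slice, the requests of one suffix of the arrival order gain delay at unit rate and the others gain none.

\paragraph{Using only recent paths.}
The second stage couples two requests once the forest joins them by a path on which no request is much older than the earlier of the two. Delayed eligibility rules were used in~\cite{AJ20,DW26,ACKPZ26}, but those rules make a pair wait in proportion to its distance. Ours ignores the length of the path, and this keeps the total delay at $O(\OPT)$. For the proof, view arrival time as height. Two requests that cannot be coupled are separated by a deep valley. We charge the valley to the prominence of a peak, defined by the elder rule of persistent homology~\cite{EH10}. The prominences sum to at most the cost of the forest.

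\paragraph{Matching in batches.}
The third stage groups couples by their delay, rounded up to a power of $\mu$, and matches each batch optimally. Since the paths are recent, an edge serves at most two batches per scale. In a metric with no long rough line, very short edges make little progress, so an edge counts at only $O(1+\log_\mu N)$ scales. This last step is a quantitative variant of a theorem of Laakso, published in~\cite{TW05}, which characterizes snowflake metrics by the absence of approximate line segments.

\subsection{Related Work}

For linear delays, the ratio $O(\log^2n+\log\Delta)$ of~\cite{EKW16} was improved to $O(\log n)$ by Azar, Chiplunkar and Kaplan~\cite{ACK17}, who also gave a deterministic $O(h)$-competitive algorithm on trees of height $h$. Azar, Ren and Vainstein~\cite{ARV21} obtained $O(\log n)$ for identical concave delays. These algorithms for general metrics, like that of~\cite{AGLSU26}, rely on random tree embeddings. The lower bound $\Omega(\sqrt{\log n})$ of~\cite{ACK17} was raised to $\Omega(\log n/\log\log n)$ by Ashlagi et al.~\cite{Ash17}.

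Deterministic ratios on unknown metrics were at first polynomial in $m$~\cite{BKS17,BKLS18,AJ20,DU23}. Dufay and Wattenhofer~\cite{DW26} reached $O(\log^5m)$. Ahmadian et al.~\cite{ACKPZ26} and, independently, Kuo~\cite{Kuo26} then reached $O(\log m)$. The former also treat concave delays, and the latter also treats the bipartite problem. Convex delays and delays that depend on the set of pending requests behave differently; see~\cite{LPWW18,DU23,GSU26}.

\paragraph{Paper Organization:}
Section~\ref{sec:prelim} introduces slices and relates line size to snowflake metrics. Section~\ref{sec:reduction} reduces subadditive delays to noncrossing delays; it is needed only for Theorem~\ref{thm:kappa}. We describe the algorithm in Section~\ref{sec:alg}, analyze it in Section~\ref{sec:analysis}, and prove the lower bound in Section~\ref{sec:lower}. Section~\ref{sec:conclusion} lists open problems.

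\section{Preliminaries}\label{sec:prelim}

\subsection{Problem Definition and Notation}

An instance has a finite, even number of requests. We write $u\prec v$ if $u$ arrives before $v$, breaking ties arbitrarily. We set $f_r(t)=0$ for $t\le a(r)$. As in~\cite{AGLSU26}, each $f_r$ is the integral of its rate $f'_r\ge0$ and tends to infinity, and at time $t$ the algorithm knows the restriction of $f_r$ to $[0,t]$ for every request that has arrived. It also knows the distances between these requests. We write $d(u,v)$ for $d(\ell(u),\ell(v))$.

The connection cost and the delay cost of our algorithm are $\ALG_d$ and $\ALG_t$. An algorithm is $\alpha$-competitive if its expected total cost is at most $\alpha\cdot\OPT$ on every instance.

\begin{definition}[Noncrossing delays \cite{AGLSU26}]
An instance is \emph{noncrossing} if, for all $u\prec v$, the function $f_u-f_v$ is nonnegative and nonincreasing on $[a(v),\infty)$.
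\end{definition}

For $u\prec v$ and the edge $e=uv$, let $D(e)=D(u,v)=f_u(a(v))$ and $c(e)=d(e)+D(e)$. We extend $d$, $D$ and $c$ additively to sets of edges. If $M^*$ is the matching of an optimal solution, then $\OPT=c(M^*)$. In a noncrossing instance,
\begin{equation}\label{eq:lip}
 0\le f_u(t)-f_v(t)\le D(u,v)\qquad\text{for all $u\prec v$ and all $t$.}
\end{equation}
Applying \eqref{eq:lip} along a minimal cover shows that noncrossing instances are $1$-subadditive. We will use the following standard fact twice.

\begin{observation}\label{obs:pair}
If every component of a forest contains an even number of marked vertices, then the marked vertices can be paired by edge-disjoint paths.
\end{observation}
\begin{proof}
Pair them within components so that the paths have the fewest edges in total. If two paths shared an edge, then pairing the two ends on each side of that edge would use fewer.
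\end{proof}

\subsection{Slices}

Fix a noncrossing instance. We ignore the null set of times at which a request arrives, the algorithm acts, or some $f_r$ is not differentiable.

\begin{definition}[Slices]
A \emph{slice} is a pair $(t,\theta)$ with $t,\theta>0$. Its set of requests is $U=\{r: f'_r(t)>\theta\}$. The slice \emph{cuts} an edge if exactly one endpoint of the edge is in $U$. The number of edges of a set $E$ that it cuts is $\cut(E)$.
\end{definition}

All requests in $U$ have arrived by time $t$. By the noncrossing property, $U$ is a suffix of the arrived requests in the order $\prec$. An integral without limits is taken over all slices, with respect to $dt\,d\theta$. The delay that $r$ gains during a time interval equals the measure of the slices in that interval with $r\in U$.

\begin{lemma}\label{lem:slice}
For $u\prec v$, the slices in which $u\in U$ and $v$ has not arrived have measure $D(u,v)$. Moreover, $\int\cut(E)\le2D(E)$ for every set $E$ of edges.
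\end{lemma}
\begin{proof}
The first measure is $f_u(a(v))$. After time $a(v)$, a slice can cut $uv$ only if $v\in U$ and $u\notin U$. These slices have measure $\int_{a(v)}^\infty(f'_v-f'_u)\,dt$, which is at most $D(u,v)$ by \eqref{eq:lip}.
\end{proof}

\subsection{Rough Lines and Flaked Metrics}

\begin{observation}\label{obs:size}
An $n$-point metric of aspect ratio $\Delta$ has line size at most $\min\{n,2\Delta+1\}$. Every ultrametric has line size $O(1)$.
\end{observation}
\begin{proof}
Consider a rough line with $s\ge1$ steps. Its points are distinct, its ends are at distance at least $s\delta$, and some step has length at most $2\delta$. This gives the first bound. In an ultrametric, any $j$ consecutive steps include one of length at least $j\delta$. Hence $2s\ge\sum_{j\ge1}\lfloor s/j\rfloor=\Omega(s\log s)$.
\end{proof}

\begin{definition}[Flaked metrics]
For $\eps>0$, a metric space $Y$ is \emph{$\eps$-flaked} if every sequence $y_0,\dots,y_s$ in $Y$ satisfies
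\begin{equation}\label{eq:flake}
 d(y_0,y_s)^{1+\eps}\le11\sum_{i=1}^s d(y_{i-1},y_i)^{1+\eps}.
\end{equation}
\end{definition}

For a finite space, this property can be tested by computing shortest paths under $d^{1+\eps}$.

\begin{lemma}[Snowflake Lemma]\label{lem:flake}
If $Y$ has line size at most $N$ and $(64N)^{\eps}\le4/3$, then $Y$ is $\eps$-flaked.
\end{lemma}
\begin{proof}
We prove \eqref{eq:flake} by induction on $s$. It is trivial if $s\le1$ or $y_0=y_s$, so scale to $d(y_0,y_s)=1$. Let $\delta=1/(8N)$, so that $\delta^\eps\ge(\delta/8)^\eps\ge3/4$. Call a step \emph{long} if its length exceeds $\delta/8$. If the long steps have total length at least $1/8$, then the right side of \eqref{eq:flake} is at least $11\cdot\frac34\cdot\frac18>1$. Assume from now on that their total length is less than $1/8$.

Let $\varphi(y)=d(y_0,y)$ and $x_0=y_0$. Let $x_{i+1}$ be the first point of the sequence after $x_i$ with $\varphi(x_{i+1})\ge\varphi(x_i)+\delta$, and let $x_k$ be the last point defined in this way. The difference $\varphi(x_{i+1})-\varphi(x_i)$ is at most $\delta$ plus the length of the step that enters $x_{i+1}$. Therefore
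\[
 1=\varphi(y_s)<\varphi(x_k)+\delta\le\tfrac98k\delta+\tfrac18+\delta .
\]
As $\delta\le1/8$, we get $k\delta>2/3$, and so $k>N$. Thus $x_0,\dots,x_k$ is not a rough line. Since $d(x_i,x_j)\ge\delta|i-j|$, it follows that $\sum_i d(x_i,x_{i+1})>2k\delta>4/3$.

Each of the $k\ge2$ pieces of the sequence between consecutive points $x_i$ has fewer than $s$ steps. By induction, the right side of \eqref{eq:flake} is at least
\[
 \sum_i d(x_i,x_{i+1})^{1+\eps}\ge\delta^\eps\sum_i d(x_i,x_{i+1})\ge1.\qedhere
\]
\end{proof}

\section{A Reduction to Noncrossing Delays}\label{sec:reduction}

In this section we replace subadditive delays by noncrossing ones, online and without clairvoyance.

\begin{lemma}[Reduction to Noncrossing]\label{lem:reduction}
For every $\kappa$-subadditive instance there are noncrossing delay functions $g_r$ with $f_r/(4\kappa)\le g_r\le4f_r$, such that $g_r(t)$ is determined by the input up to time $t$.
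\end{lemma}

We define $g_r(t)$ as the cheapest way to cover $[a(r),t]$ by tickets from a laminar family, much as in the parking permit problem~\cite{Mey05}.

\subsection{Windows and Tickets}

For an arrival time $s$ and a time $t\ge s$, let $h(s,t)$ be the infimum of $\sum_i f_{r_i}(t_i)$ over all finite covers of $[s,t]$ by intervals $[a(r_i),t_i]$. We may require $t_i\le t$, so $h(s,t)$ is known at time $t$. By definition,
\begin{equation}\label{eq:h}
 f_r(t)/\kappa\le h(a(r),t)\le f_r(t).
\end{equation}
The function $h$ is \emph{subadditive}: if intervals $[s_i,t_i]$ that start at arrival times cover $[s,t]$, then $h(s,t)\le\sum_ih(s_i,t_i)$. In particular, it is monotone under inclusion. Extending the interval of a cover that contains $t$ shows that $h(s,t')-h(s,t)\le\sum_r(f_r(t')-f_r(t))$ for $t'\ge t$. So $h(s,\cdot)$ is absolutely continuous on bounded intervals.

The arrival times divide the time after the first arrival into half-open \emph{gaps}, the last of which is unbounded. Let $s(t)$ be the start of the gap that contains $t$. Let $\lambda$ be the measure with $\lambda([s(t),t])=h(s(t),t)$ for all $t$.

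\begin{definition}[Windows and tickets]
For each $j\in\mathbb Z$ we group consecutive gaps into \emph{$j$-windows}. A window of every level begins at the first arrival time. At a later arrival time $s$, let $b_i$ be the start of the current $i$-window. A new $j$-window begins at $s$ if and only if $h(b_i,s)\ge2^i$ for all $i\le j$. The \emph{ticket} of a $j$-window is the set of its times $t$ with $h(s(t),t)<2^j$, and it has \emph{price} $2^j$.
\end{definition}

Every $(j-1)$-window lies in a $j$-window, so the tickets form a laminar family.

\begin{claim}\label{clm:ticket}
Let $T$ be the ticket of a $j$-window that starts at $b$. Then $h(b,t)\le3\cdot2^j$ for all $t\in T$. Moreover, $T$ meets each gap of the window in an initial segment of $\lambda$-measure at most $2^j$, and it contains all of these gaps except possibly the last.
\end{claim}
\begin{proof}
Let $t\in T$ and $s=s(t)$. As $h(s,t)<2^j$, it suffices to show that $h(b,s)\le2^{j+1}$. We may assume $s>b$. Let $b_k$ be the start of the $k$-window that contains $s$. No $j$-window began at $s$, so $h(b_i,s)<2^i$ for some $i\le j$. For $i<k\le j$, either $b_k=b_{k-1}$, or a $(k-1)$-window began at $b_{k-1}$ while no $k$-window did. In both cases $h(b_k,b_{k-1})<2^k$. By subadditivity, $h(b,s)\le\sum_{k=i}^j2^k<2^{j+1}$.

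The statement on initial segments holds by definition. Finally, suppose that $h(s(t),t)\ge2^j$ for some $t$, and that the gap of $t$ ends at an arrival time $s'$. At that time $h(b_i,s')\ge2^j$ for all $i$, by monotonicity, so a new $j$-window begins.
\end{proof}

\subsection{The Surrogate Delays}

For a bounded interval $I$, let
\[
 \Gamma(I)=\inf_A\Bigl(\price(A)+\lambda\bigl(I\setminus\textstyle\bigcup A\bigr)\Bigr),
\]
where $A$ ranges over finite collections of tickets. We define $g_r(t)=\Gamma([a(r),t])$ for $t\ge a(r)$. This value is known at time $t$. It is nondecreasing in $t$, and $g_r(t')-g_r(t)\le\lambda([t,t'])$, so $g_r$ is the integral of its rate. Lemma~\ref{lem:reduction} follows from \eqref{eq:h} and the next two claims.

\begin{claim}
$\frac14h(a(r),t)\le g_r(t)\le4h(a(r),t)$.
\end{claim}
\begin{proof}
Let $I=[a(r),t]$. Suppose that $h(a(r),t)<2^j$. By monotonicity, at most one $j$-window begins in $(a(r),t]$, and every time in $I$ belongs to the ticket of its $j$-window. Hence $\Gamma(I)\le2\cdot2^j$. Taking the infimum over such $j$ gives the upper bound.

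For the lower bound, fix a finite collection $A$ of tickets that meet $I$. We cover $I$ by two kinds of intervals. For each $T\in A$, take the interval from the start of its window to $\sup(T\cap I)$. By Claim~\ref{clm:ticket} and continuity, its $h$-value is at most $3\price(T)$. For each gap whose intersection $J$ with $I$ is not contained in $\bigcup A$, take the closure of $J$. Its $h$-value is
\[
 \lambda(J)=\lambda\bigl(J\setminus\textstyle\bigcup A\bigr)+\lambda\bigl(J\cap\textstyle\bigcup A\bigr).
\]
If the last term is positive, then it is at most the price of the most expensive ticket of $A$ that meets $J$. That ticket does not contain the gap, so the gap is the last one of its window, and each ticket is charged for at most one gap. By subadditivity, $h(a(r),t)\le4\price(A)+\lambda(I\setminus\bigcup A)$.
\end{proof}

\begin{claim}
The functions $g_r$ are noncrossing.
\end{claim}
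\begin{proof}
Let $u\prec v$. Since $\Gamma$ is monotone, $g_u\ge g_v$. For $a(v)\le t\le t'$, put $I=[a(u),t]$ and $I'=[a(v),t']$. The required inequality $g_u(t')-g_v(t')\le g_u(t)-g_v(t)$ says that
\[
 \Gamma(I\cup I')+\Gamma(I\cap I')\le\Gamma(I)+\Gamma(I').
\]
Take collections $A$ for $I$ and $A'$ for $I'$. Split their multiset union into $A^+$, which has one copy of each inclusion-maximal ticket, and the remainder $A^-$. The members of $A^+$ are disjoint, by laminarity. So $A^+$ covers every time covered by $A$ or $A'$, and $A^-$ covers every time covered by both. Use $A^+$ for $I\cup I'$ and $A^-$ for $I\cap I'$. The total price is unchanged, and no time is left uncovered more often than before.
\end{proof}

\section{The Algorithm}\label{sec:alg}

Throughout Sections~\ref{sec:alg} and~\ref{sec:analysis} the delays are noncrossing. The algorithm has a parameter $\kappa\ge1$, which equals $1$ for Theorems~\ref{thm:main} and~\ref{thm:every}. We will prove the following.

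\begin{proposition}\label{prop:upper}
If the set of request locations has line size at most $N$, then
\[
 \ALG_d+\kappa\cdot\ALG_t\le O(\Lambda(N,\kappa))\cdot\OPT.
\]
\end{proposition}

A request is first \emph{free}, then \emph{waiting}, then \emph{coupled}, and finally matched. Only the last step is an actual decision. Simultaneous events are handled one at a time, with arrivals first and the three stages in order.

\subsection{Buying a Forest}

The first stage maintains a forest $G$ on the arrived requests, whose components are called \emph{clusters}, and a subforest $F$ of \emph{bought} edges. A cluster of odd size has exactly one free request, and a cluster of even size has none. A new request is free and forms its own cluster. The \emph{speed} $\sigma_S(t)$ of a cluster $S$ is the delay rate of its free request, or $0$ if $|S|$ is even.

Each pair $e=uv$ of arrived requests has a counter $z_e$, initially $0$. While $u$ and $v$ lie in different clusters $S$ and $S'$, the counter grows at rate
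\begin{equation}\label{eq:rate}
 \min\{\sigma_S,f'_u,f'_v\}+\min\{\sigma_{S'},f'_u,f'_v\}.
\end{equation}
Otherwise it is frozen. When $z_e=12\,c(e)$ and the ends of $e$ lie in different clusters, we add $e$ to $G$, which merges the two clusters. If both were odd, then their two free requests become waiting, and we buy all edges of the path between them in $G$.

We write $F_t$ for the forest bought by time $t$, and $F$ for the final one. By \eqref{eq:rate},
\begin{equation}\label{eq:short}
 12\,c(e)=z_e\le2f_u(t)\qquad\text{for every $e\in F_t$ and each endpoint $u$ of $e$.}
\end{equation}

\subsection{Forming Couples}

Two waiting requests $p\prec q$ form a \emph{couple} as soon as $F_t$ contains a path between them on which every request $x$ satisfies
\begin{equation}\label{eq:couple}
 f_x(t)\le2f_p(t).
\end{equation}
The path may pass through requests in any state, including matched ones. We call it the \emph{path} of the couple, and we call $w=f_p(t)$ the \emph{weight} of the couple.

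Requests start and stop waiting in pairs that are connected in $F_t$. Hence every component of $F_t$ contains an even number of waiting requests.

\subsection{Matching in Batches}

A couple of weight $0$ is matched at once. By \eqref{eq:short} and \eqref{eq:couple}, this costs nothing. Now consider a couple of weight $w>0$.

\begin{definition}[Class and level]
The \emph{class} of the couple is the least integer $i\ge1$ such that the set of locations seen so far is $4^{-i}$-flaked. Let $\mu_i=2+2^i/\sqrt\kappa$. The \emph{level} of the couple is the integer power $L$ of $\mu_i$ with $w\le L<\mu_iw$.
\end{definition}

The class exists by Lemma~\ref{lem:flake}. The couple joins the open \emph{batch} of type $(i,L)$. If no such batch is open, we open one, and let its \emph{clock} be the latest request $b$ that has arrived. At this moment $f_b\le w\le L$. The batch closes when $f_b$ reaches $3L$. The algorithm then matches the requests of the batch by a minimum-cost perfect matching under $d$, disregarding how they were coupled.

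\begin{remark}
Every request is eventually matched. Two requests $u\prec v$ cannot stay free forever, since their counter would grow at rate $2f'_u$ and $f_u$ is unbounded. As the number of requests is even, all of them stop being free. Two connected requests $p\prec q$ cannot wait forever, since $f_p$ is unbounded while $f_x-f_p$ is bounded above by \eqref{eq:lip}. Finally, every batch closes because the delay of its clock is unbounded.
\end{remark}

\section{Algorithm Analysis}\label{sec:analysis}

\paragraph{Section overview.}
Section~\ref{sec:forest} shows that the first stage costs $O(\OPT)$. Section~\ref{sec:waiting} charges the delay of the second stage to the forest $F$. Section~\ref{sec:batches} bounds the cost of the batches and proves Proposition~\ref{prop:upper}.

\paragraph{Notation.}
Let $W_0$ be the total delay that requests gain while they are free. Let $W$ be the total delay that they gain while they are free or waiting.

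\subsection{Charging the Forest to $\OPT$}\label{sec:forest}

In a slice $(t,\theta)$, call a cluster of time $t$ \emph{active} if it has a free request and that request lies in $U$. Then $W_0$ is the integral of the number of active clusters. By \eqref{eq:rate}, the final value of a counter $z_{uv}$ is the integral, over the slices in which $u,v\in U$ lie in different clusters, of the number of these two clusters that are active.

\begin{lemma}\label{lem:free}
$W_0\le2D(F)+14\,\OPT$.
\end{lemma}
\begin{proof}
Fix a slice and an active cluster $S$. Apart from its free request, $S$ consists of pairs that are joined by bought paths inside $S$. So if no edge of $F$ inside $S$ is cut, then $|S\cap U|$ is odd, and some edge of $M^*$ leaves $S\cap U$. Hence at least one of the following exists:
\begin{enumerate}[label=(\roman*),noitemsep]
\item a cut edge of $F$ whose endpoint in $U$ lies in $S$;
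\item a cut edge of $M^*$ whose endpoint in $U$ lies in $S$;
\item an edge $uv\in M^*$ with $u,v\in U$, $u\in S$ and $v\notin S$.
\end{enumerate}
At most $\cut(F)+\cut(M^*)$ clusters fall under (i) or (ii). The integral of the number of active clusters that fall under (iii) is at most $\sum_{e\in M^*}z_e\le12\,c(M^*)$. Lemma~\ref{lem:slice} now gives $W_0\le2D(F)+2D(M^*)+12\,c(M^*)$.
\end{proof}

The next lemma adapts the degree count of~\cite{GW95} to slices.

\begin{lemma}\label{lem:degree}
$12\,c(F)\le2W_0+2D(F)$.
\end{lemma}
\begin{proof}
Fix a slice $(t,\theta)$. Let $H$ be the graph on the clusters of time $t$ whose edges are the edges of the final forest $F$ that join requests of $U$ in different clusters. The final $G$ is a forest in which each of these clusters spans a subtree, so $H$ is a forest. Also,
\begin{equation}\label{eq:degint}
 12\,c(F)=\sum_{e\in F}z_e=\int\sum_{S\text{ active}}\deg_H(S).
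\end{equation}
The non-isolated vertices of a forest have average degree less than $2$. So the integrand is at most twice the number of active clusters, plus the number of inactive clusters of degree $1$.

Let $S$ be an inactive cluster of degree $1$, and let $uv$ be its edge in $H$, with $u\in S$. This edge lies on a path $\pi$ that is bought after time $t$. Follow $\pi$ from $u$, away from $v$. The end of $\pi$ that we reach is not in $S\cap U$: otherwise it would be free at time $t$, and $S$ would be active. So we traverse an edge $xy$ with $x\in S\cap U$ and $y\notin S\cap U$. If $y$ were in $U$, this would be a second edge of $H$ at $S$. Thus $xy$ is a cut edge of $F$ whose endpoint in $U$ lies in $S$.

It follows that there are at most $\cut(F)$ inactive clusters of degree $1$. The lemma follows from \eqref{eq:degint} and Lemma~\ref{lem:slice}.
\end{proof}

Since $D(F)\le c(F)$, the two lemmas give $12\,c(F)\le6\,c(F)+28\,\OPT$. Therefore
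\begin{equation}\label{eq:stage1}
 c(F)\le5\,\OPT\qquad\text{and}\qquad W_0\le24\,\OPT.
\end{equation}

\subsection{Charging the Waiting Requests to the Forest}\label{sec:waiting}

The following notions refer to the final forest $F$ and are used only in the analysis.

\begin{definition}[Peaks and minor edges]
Let $e=xy\in F$ with $x\prec y$, and write $\base(e)=x$. The \emph{branch} of $e$ is the component that contains $y$ in the subforest of $F$ induced by the requests later than $x$. The latest request of the branch is $\peak(e)$. Edges with the same base have disjoint branches. Among them, the edge with the latest peak is \emph{major} and the others are \emph{minor}. The \emph{prominence} of $e$ is $P(e)=D(\base(e),\peak(e))$.
\end{definition}

\begin{lemma}[Total Prominence]\label{lem:prom}
$\sum_{e\text{ minor}}P(e)\le D(F)$.
\end{lemma}
\begin{proof}
First, distinct minor edges have distinct peaks. Suppose that minor edges $e\ne e'$ have the same peak $s$. Their bases differ, say $\base(e')\prec\base(e)=x$. The branch of $e'$ contains $s$. It therefore contains the branch of $e$, the request $x$, and the branch of the major edge at $x$. The last of these contains a request later than $s$, a contradiction.

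Now fix a slice $(t,\theta)$, and call a request \emph{future} if it has not arrived by time $t$. Let $e$ be a minor edge such that $\base(e)\in U$ and $\peak(e)$ is future. Walk in $F$ from $\peak(e)$ to $\base(e)$. Let $x$ be the first request on the way that is not future, and let $y$ be the request just before it. Since $x\succeq\base(e)$ and $U$ is a suffix of the arrived requests, $x\in U$.

Consider the component of $y$ in the subforest induced by the future requests. It contains $\peak(e)$ and lies within the branch of $e$, so $\peak(e)$ is its latest request. Hence the edge $xy$ determines $\peak(e)$, and thus it determines $e$.

So in every slice, the number of minor edges with base in $U$ and future peak is at most the number of edges of $F$ that join $U$ to a future request. By Lemma~\ref{lem:slice}, the integrals of these two numbers are $\sum_{e\text{ minor}}P(e)$ and $D(F)$.
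\end{proof}

\begin{lemma}\label{lem:wait}
$W\le W_0+8D(F)\le64\,\OPT$.
\end{lemma}
\begin{proof}
The difference $W-W_0$ is the integral of the number of waiting requests in $U$. Fix a slice $(t,\theta)$. By Observation~\ref{obs:pair}, we can pair all waiting requests by edge-disjoint paths of $F_t$. At most $\cut(F)$ of these paths contain a cut edge. Every other path with an end in $U$ lies entirely in $U$.

Consider such a path, with ends $p\prec q$, and let $x$ be its earliest request. By \eqref{eq:lip}, $x$ has the largest delay on the path. Since $p$ and $q$ have not been coupled, $f_x(t)>2f_p(t)\ge2f_q(t)$. In particular, $x$ is an interior vertex. Both edges of the path at $x$ have base $x$, so at least one of them, say $e$, is minor. The branch of $e$ contains $p$ or $q$, and hence $f_{\peak(e)}(t)\le f_p(t)<f_x(t)/2$. By \eqref{eq:lip}, $P(e)\ge f_x(t)-f_{\peak(e)}(t)>f_x(t)/2$. Thus
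\begin{equation}\label{eq:alive}
 \base(e)\in U\qquad\text{and}\qquad f_{\base(e)}(t)<2P(e).
\end{equation}
Different paths yield different edges $e$. So the number of waiting requests in $U$ is at most $2\cut(F)$ plus twice the number of minor edges that satisfy \eqref{eq:alive}.

For a fixed $e$, the slices that satisfy \eqref{eq:alive} have measure at most $2P(e)$. By Lemmas~\ref{lem:slice} and~\ref{lem:prom},
\[
 W-W_0\le4D(F)+4\sum_{e\text{ minor}}P(e)\le8D(F).
\]
The last bound in the statement follows from \eqref{eq:stage1}.
\end{proof}

\subsection{Charging the Batches}\label{sec:batches}

We may assume that some batch is opened, since otherwise the algorithm pays nothing. Let $i^*$ be the largest class that occurs. By Lemma~\ref{lem:flake}, the locations are $4^{-i}$-flaked whenever $4^i\ge3(6+\log N)$. Hence
\begin{equation}\label{eq:class}
 4^{i^*}\le12(6+\log N).
\end{equation}
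The weights of all couples sum to at most $W$, so their levels sum to at most $\mu_{i^*}W$.

\begin{lemma}[Bounding the Delay]\label{lem:delay}
$\ALG_t\le8\mu_{i^*}W$.
\end{lemma}
\begin{proof}
Let a batch of level $L$ with clock $b$ be open from time $t_0$ to time $t_1$, and let $r$ be one of its requests. If $r\succeq b$, then $f_r(t_1)\le f_b(t_1)=3L$. Suppose that $r\prec b$. The delay of $r$ was at most $L$ when it joined the batch, so $f_r(t_0)\le L$. By the noncrossing property, $f_r(t_1)\le f_r(t_0)+f_b(t_1)-f_b(t_0)\le4L$. So the two requests of a couple of level $L$ incur delay at most $8L$ in total.
\end{proof}

For a batch $B$, let $E_B\subseteq F$ be the union of the paths of its couples.

\begin{claim}\label{clm:congestion}
An edge $e$ lies in $E_B$ for at most two batches $B$ of each type $(i,L)$, and for none if $L<d(e)$.
\end{claim}
\begin{proof}
Let $u$ be an endpoint of $e$. When $e$ lies on the path of a new couple of level $L$, condition \eqref{eq:couple} gives $f_u\le2L$. By \eqref{eq:short}, $d(e)\le c(e)\le L$.

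Let $B$ be the first batch of this type with $e\in E_B$, and let $B'$ be the next batch of this type. The request $u$ has arrived when $B'$ opens, so it is no later than the clock of $B'$. Once $B'$ has closed, $f_u\ge3L$, and no further couple of level $L$ can use $e$.
\end{proof}

\begin{lemma}[Bounding the Connection Cost]\label{lem:conn}
$\displaystyle\ALG_d\le\mu_{i^*}W+88\,d(F)\,\frac{4^{i^*}}{\ln\mu_{i^*}}$.
\end{lemma}
\begin{proof}
Consider a batch $B$ of type $(i,L)$ with $k$ couples, and let $\eps=4^{-i}$. Every component of $E_B$ contains an even number of requests of $B$, so these requests can be paired by $k$ edge-disjoint paths in $E_B$. All locations on these paths had been seen when the last couple joined $B$, so they form an $\eps$-flaked space. For one of the paths $\pi$, with ends $u$ and $v$, we get
\[
 d(u,v)\le L+L^{-\eps}d(u,v)^{1+\eps}\le L+11\sum_{e\in\pi}d(e)\Bigl(\frac{d(e)}L\Bigr)^{\eps}.
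\]
The algorithm matches $B$ optimally, so its connection cost on $B$ is at most
\[
 kL+11\sum_{e\in E_B}d(e)\Bigl(\frac{d(e)}L\Bigr)^{\eps}.
\]
Over all batches, the terms $kL$ sum to at most $\mu_{i^*}W$. For the other terms, fix an edge $e$ and a class $i$. The levels of this class are powers of $\mu_i$, so by Claim~\ref{clm:congestion} the total contribution of $e$ in class $i$ is at most
\[
 22\,d(e)\sum_{j\ge0}\mu_i^{-j\eps}\le22\,d(e)\Bigl(1+\frac{4^i}{\ln\mu_i}\Bigr)\le44\,d(e)\,\frac{4^i}{\ln\mu_i}.
\]
Here we used $1/(1-\exp(-y))\le1+1/y$ for $y>0$, and $\ln\mu_i\le4^i$. Since $\mu_{i+1}\le2\mu_i\le\mu_i^2$, the quantity $4^i/\ln\mu_i$ at least doubles when $i$ increases by one. Summing over $i\le i^*$ and $e\in F$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Let $y=4^{i^*}/\kappa$, so that $\mu_{i^*}=2+\sqrt y$. By \eqref{eq:stage1} and Lemmas~\ref{lem:wait}, \ref{lem:delay} and~\ref{lem:conn},
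\[
 \ALG_d+\kappa\cdot\ALG_t
 \le\kappa\Bigl(576\,(2+\sqrt y)+\frac{440\,y}{\ln(2+\sqrt y)}\Bigr)\OPT
 =O\Bigl(\kappa+\frac{\kappa y}{\log(2+y)}\Bigr)\OPT.
\]
Let $x=(\log N)/\kappa$. By \eqref{eq:class}, $y\le72+12x$. The function $y/\log(2+y)$ is increasing, so the factor in front of $\OPT$ is $O\bigl(\kappa+\kappa x/\log(2+x)\bigr)=O(\Lambda(N,\kappa))$.
\end{proof}

Taking $\kappa=1$ proves the upper bound of Theorem~\ref{thm:every}. Since the line size of the locations is at most $n$, it also proves Theorem~\ref{thm:main}.

For Theorem~\ref{thm:kappa}, run the algorithm with parameter $\kappa$ on the delays $g_r$ of Lemma~\ref{lem:reduction}. Its true cost is at most $\ALG_d+4\kappa\cdot\ALG_t$, with $\ALG_t$ measured under $g$. The optimum under $g$ is at most four times the true optimum. So Proposition~\ref{prop:upper} gives the ratio $O(\Lambda(N,\kappa))$.

\begin{remark}
The algorithm looks at the delays of matched requests, as the model of~\cite{AGLSU26} permits. For noncrossing delays this can be avoided by running it on estimates $\hat f_v$, which start at $0$. Let $t_0$ be the time of the most recent arrival or match. For an arrived request $v$, let $p\preceq v\preceq q$ be the nearest pending requests on each side, using the zero function for a missing one. Set
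\[
 \hat f_v(t)=\max\bigl\{\hat f_v(t_0)+f_p(t)-f_p(t_0),\ f_q(t)\bigr\}.
\]
By induction, $\hat f_v\le f_v$, with equality while $v$ is pending. The formula holds with the same $p$ and $q$ for all requests between two consecutive pending ones, including those two. Since $f_q-f_p$ is nondecreasing when $q$ exists, the estimates are noncrossing. They tend to infinity if some request stays pending forever; otherwise, extend them linearly after the last match. Passing to the estimates preserves the cost of the algorithm and does not increase the optimum.
\end{remark}

\section{A Lower Bound on Every Metric}\label{sec:lower}

The following proposition completes the proofs of Theorems~\ref{thm:every} and~\ref{thm:kappa}. As in the lower bounds of~\cite{ACK17,Ash17} for the line, requests arrive in phases on sparser and sparser grids. We adapt this idea to rough lines and add hidden delay rates to obtain the dependence on $\kappa$.

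\begin{proposition}\label{prop:lower}
Let $X$ contain a rough line with $N$ points, and let $\kappa\ge1$. Every randomized nonclairvoyant algorithm on $X$ has competitive ratio $\Omega(\Lambda(N,\kappa))$ on instances in which all delay rates are $1$ or $\kappa$.
\end{proposition}

These instances are $\kappa$-subadditive. For $\kappa=1$ the delays are identical and linear, so clairvoyance is of no help.

\paragraph{The random instance.}
Let $x_1,\dots,x_N$ be the rough line, and choose units so that $\delta=1$. Let $\rho=\lceil2+(\log N)/\kappa\rceil$, and let $R$ be the number of integers $i\ge1$ with $2\rho^i\le N$. Then
\begin{equation}\label{eq:R}
 \log_\rho N-2\le R\le\log N\le\kappa\rho,
\end{equation}
so $\kappa+R=\Omega(\Lambda(N,\kappa))$. For $1\le i\le R$, let $n_i=2\lfloor N/(2\rho^i)\rfloor$ and $X_i=\{x_{k\rho^i}:1\le k\le n_i\}$. The points of $X_i$ are at pairwise distance at least $\rho^i$, and $N/2\le n_i\rho^i\le N$. Fix an even integer $Q\ge2(R+1)\kappa(\kappa+R)N$. The instance consists of consecutive phases, each a half-open time interval.
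\begin{itemize}
\item Phase $0$ has length $1/\kappa$. At its start, $Q$ requests arrive at every point $x_k$, and one more arrives at $x_1$. They all have rate $1$ during this phase. At its end, $R+1$ of the $Q$ requests at each point are chosen uniformly at random to be \emph{patient}, and they keep rate $1$ forever. From then on, all other requests have rate $\kappa$, including those that arrive later.
\item Phase $i$, for $1\le i\le R$, has length $\rho^i/\kappa$. At its start a fair coin is tossed. If it shows heads, then one request arrives at every point of $X_i$.
\item The final phase has length $N$. At its end, one request arrives at $x_1$.
\end{itemize}

\begin{lemma}\label{lem:optlow}
For every outcome, $\OPT\le7N$.
\end{lemma}
\begin{proof}
Match every request that arrives after time $0$, on arrival, to a patient request at the same point. Phase $i$ starts by time $2\rho^{i-1}/\kappa$, so its requests cost at most $2N/(\kappa\rho)$. By \eqref{eq:R}, this sums to at most $2N$ over all phases. The last request arrives by time $2\rho^R/\kappa+N\le3N$, so it costs at most $3N$. An even number of the initial requests are left. Match them at time $0$, consecutively along the rough line, at cost at most $2N$.
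\end{proof}

\begin{lemma}\label{lem:alglow}
Every deterministic nonclairvoyant algorithm has expected cost at least $(\kappa+R)N/16$.
\end{lemma}
\begin{proof}
The input in phase $0$ is deterministic. Let $K$ be the number of requests that stay pending throughout this phase. If $K\ge\kappa(\kappa+R)N$, then their delay already proves the lemma. Otherwise, by the choice of $Q$, with probability at least $1/2$ none of them is patient. Condition on any such choice of the patient requests. From then on, every pending request has rate $\kappa$.

An odd number of requests arrive before the final phase, so this phase costs at least $\kappa N$. Now fix $1\le i\le R$ and condition on the earlier coins. Let $Y$ be the set of requests that are still pending when phase $i$ starts, and let $Z$ be the $n_i$ requests that arrive on heads. Let $M_0$ and $M_1$ be the matches made during the phase on tails and on heads, respectively.

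In the multigraph $M_0\cup M_1$ on $Y\cup Z$, all degrees are at most $2$, and the requests of $Z$ have degree at most $1$. So at least $n_i/2$ components are paths, possibly of one vertex, with an end in $Z$. If such a path joins two distinct requests of $Z$, then its length is at least $\rho^i$. Otherwise, it is a single request of $Z$ that $M_1$ misses, or it ends at a request of $Y$ that one of $M_0$ and $M_1$ misses. That request is pending throughout the phase in one of the two runs, and gains delay $\rho^i$ there.

The costs of phase $i$ in the two runs therefore sum to at least $n_i\rho^i/2\ge N/4$. So the expected cost of the phase is at least $N/8$. Altogether, the expected cost is at least $\frac12(\kappa N+RN/8)$.
\end{proof}

By averaging, Lemma~\ref{lem:alglow} implies that every randomized algorithm has expected cost at least $(\kappa+R)N/16$ on some outcome. Together with Lemma~\ref{lem:optlow}, this proves Proposition~\ref{prop:lower}.

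\section{Concluding Remarks and Open Problems}\label{sec:conclusion}

We have determined, up to an absolute constant, the competitive ratio of online matching with linear, concave or noncrossing delays on general metrics, and the ratio for linear and for noncrossing delays on each individual metric space. In these settings, randomization, clairvoyance and advance knowledge of the metric improve the ratio by at most a constant factor.

Our proofs rely on parity throughout, and they do not cover bipartite matching with delays. For linear delays on $n$-point metrics, the randomized ratio of that problem is known to lie between $\Omega(\sqrt{\log n/\log\log n})$ and $O(\log n)$~\cite{Ash17}. It would be interesting to know whether batching helps there.

Two questions about delay functions also remain. The lower bound of Theorem~\ref{thm:kappa} hides the future rates when $\kappa>1$, and we have not determined the best ratio of clairvoyant algorithms in this range. Moreover, the theorem is tight for the class of all $\kappa$-subadditive instances, but particular families with large $\kappa$ can be easy, such as identical convex delays at a single point. A classification of all families of delay functions that admit a bounded ratio is still open.

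\section*{AI Usage}
The algorithms, proofs and text of this paper were produced by an AI system.

\end{document}
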